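\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\ii}{\mathrm i}
\newcommand{\dg}{\mathsf d}
\newcommand{\uin}{u^{\mathrm{in}}}
\newcommand{\uout}{u^{\mathrm{out}}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\rk}{rk}

\title{Random matrix statistics for quantum graphs of small resistance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Laplacian on a metric graph with $N$ edges of rationally independent lengths, with vertex conditions that spread an incoming wave over many edges. We prove that its eigenvalues have the local statistics of the GOE as $N\to\infty$, provided that the effective resistance between any two vertices is at most a fixed negative power of $\log N$. This establishes the Bohigas--Giannoni--Schmit conjecture for a class of deterministic operators on complete graphs, on expanders of polylogarithmic degree, and on tori of dimension at least two with polylogarithmic range. More generally, we treat a deterministic unitary matrix multiplied by independent phases, under a condition on the Green function of its classical dynamics. We prove that the eigenvectors are delocalized, that the scattering matrices converge to the circular ensembles, and that the eigenvalues converge to the sine process. The proof adapts the Bernoulli flow of Henheik and Knowles: the edges are connected one at a time, and the classical Green function of the current scattering matrix is almost a martingale.
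\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Bohigas, Giannoni, and Schmit \cite{BGS} conjectured that the energy levels of a quantum system with chaotic classical dynamics are locally distributed like the eigenvalues of the GOE, or of the GUE if time reversal symmetry is broken. The system is deterministic, and the statistics arise from sampling the energy. A companion conjecture of Bl\"umel and Smilansky \cite{BS} states that if such a system is opened to a few leads, then its scattering matrix is distributed according to a circular ensemble.

Kottos and Smilansky \cite{KS} proposed \emph{quantum graphs} as the simplest setting for these questions. A wave of wave number $k$ acquires the phase $k\ell_e$ along an edge $e$ of length $\ell_e$, and it is scattered at the vertices. For rationally independent lengths these phases equidistribute. One is therefore led to the unitary matrix
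\begin{equation}\label{U}
U=DS,
\end{equation}
where $S$ is deterministic and $D$ is diagonal with independent uniform phases. The classical dynamics is the Markov chain with transition probabilities $|S_{xy}|^2$. Tanner \cite{Ta} conjectured that \eqref{U} has random matrix statistics whenever this chain relaxes fast enough. The difficulty is that \eqref{U} contains only one random variable per edge and has no rotational invariance.

In this paper we assume that the Green function of the classical chain is entrywise close to the identity. Under this assumption we prove the following three statements.
\begin{description}
\item[1.\ Delocalization:] Every eigenvector is completely delocalized, up to a power of $\log N$.
\item[2.\ Universal scattering:] For any bounded set of leads, the scattering matrix converges to the COE or the CUE.
\item[3.\ Spectral universality:] The eigenvalues converge to the $\mathrm{Sine}_1$ or the $\mathrm{Sine}_2$ process.
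\end{description}
No expansion, girth, or translation invariance is required.

Our starting point is the Bernoulli flow of Henheik and Knowles \cite{HK}. They analyse the Erd\H os--R\'enyi graph by switching on its edges at independent exponential times. The process ends exactly at the law of interest, so that no Gaussian component has to be removed afterwards. We switch on the entries of $D$ in the same way.

\subsection*{Notations}
Quantities may depend on $N$ unless they are declared fixed. We write $X\lesssim Y$ or $X=O(Y)$ if $|X|\le CY$ for a constant $C$. An event has \emph{very high probability} if, for each fixed $\gamma$, it has probability at least $1-N^{-\gamma}$ once $N$ is large, uniformly in all other parameters. For a matrix, $\|\cdot\|$ is the operator norm and $|\cdot|$ is the Hilbert--Schmidt norm.

The CUE ($\beta=2$) is the law of a Haar unitary matrix $O$, and the COE ($\beta=1$) is the law of $OO^T$. If $\varphi_j\in(-\pi,\pi]$ are the eigenphases of such a matrix of size $n$, then $\sum_j\delta_{n\varphi_j}$ converges in law to the $\mathrm{Sine}_\beta$ process, which is also the bulk limit of the GOE or GUE \cite{Fo}. We use this normalization, in which the intensity is $1/(2\pi)$. Point processes carry the vague topology.

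\subsection{Results}

Consider a finite, simple, connected graph with $N$ edges. Let $R_{\max}$ be the largest effective resistance between two vertices when every edge is a unit resistor. Assign a length $\ell_e>0$ to each edge, and to each vertex $v$ a symmetric unitary matrix $\sigma^v$ indexed by the half-edges at $v$. On the space of half-edges, let $\sigma=\bigoplus_v\sigma^v$, let $J$ exchange the two halves of each edge, and let $\ell$ be the diagonal matrix of lengths. The \emph{spectrum} of the quantum graph consists of the roots $0<k_1\le k_2\le\cdots$ of
\begin{equation}\label{secular}
\det(1-e^{\ii k\ell}J\sigma)=0,
\end{equation}
counted with the dimension of the kernel. If the $\sigma^v$ are real, then the $k_j^2$ are the positive eigenvalues of the self-adjoint Laplacian with vertex conditions $(1-\sigma^v)\psi(v)=0$ and $(1+\sigma^v)\psi'(v)=0$; see \cite{BK}.

\begin{theorem}[GOE statistics for quantum graphs]\label{thm:graph}
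Fix $c>0$, and consider a sequence of quantum graphs with the following properties.
\begin{itemize}
\item[(a)] $R_{\max}+\max_{v,i,j}|\sigma^v_{ij}|^2\lesssim(\log N)^{-150}$.
\item[(b)] For every $v$, the second singular value of the doubly stochastic matrix $(|\sigma^v_{ij}|^2)_{i,j}$ is at most $1-c$.
\item[(c)] The lengths are rationally independent, and $\|\ell\|/\tr\ell\to0$.
\end{itemize}
Let $k$ be uniform on $[0,T]$. As $T\to\infty$ and then $N\to\infty$, the point process $\sum_j\delta_{(k_j-k)\tr\ell}$ converges in law to $\mathrm{Sine}_1$.
\end{theorem}

\begin{remark}[Examples]\label{rem:examples}
For every degree $d$, the Hartley matrix
\[
\sigma_{ij}=d^{-1/2}\bigl(\cos(2\pi ij/d)+\sin(2\pi ij/d)\bigr)
\]
is real, symmetric, and orthogonal. It satisfies $|\sigma_{ij}|^2\le2/d$, and the singular value in (b) is at most $\sqrt{2/d}$. Every degree is at least $1/R_{\max}$, so for this choice (a) and (b) reduce to the bound on $R_{\max}$. The same is true for Fourier matrices and for symmetric equi-transmitting matrices \cite{HSW}.

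The bound on $R_{\max}$ holds for complete graphs and for regular expanders of degree at least $(\log N)^{150}$. Next, join the points of $(\mathbb Z/L\mathbb Z)^m$ at distance at most $W$. A Fourier sum bounds $R_{\max}$ by a constant times
\[
W^{-1}+LW^{-3}\quad(m=1),\qquad W^{-2}+W^{-4}\log L\quad(m=2),\qquad W^{-m}\quad(m\ge3).
\]
Hence a polylogarithmic range $W$ suffices in every dimension $m\ge2$.
\end{remark}

Theorem \ref{thm:graph} follows from results on the general model \eqref{U}. Fix $r\in\mathbb N$, and let $V$ be a set of $N$ \emph{sites}, each carrying $r$ channels. Let $S=(S_{xy})_{x,y\in V}$ be a deterministic unitary matrix with $r\times r$ blocks. Let $D=\bigoplus_xe^{\ii\theta_x}1_r$, where the $\theta_x$ are independent and uniform on $[0,4\pi)$.

A \emph{field} is a family $f=(f_x)_{x\in V}$ of $r\times r$ matrices. We identify it with a block diagonal matrix and set $\langle f,g\rangle=\tr f^*g$. Define the operators $M$ and $\widetilde M$ on fields by
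\begin{equation}\label{M}
(Mf)_x=(SfS^*)_{xx},\qquad(\widetilde Mf)_x=(Sf\overline S)_{xx}.
\end{equation}
Their blocks are $M_{xy}=S_{xy}\otimes\overline S_{xy}$ and $\widetilde M_{xy}=S_{xy}\otimes(S^*)_{xy}$. For $r=1$, $M$ is the classical Markov matrix. The operator $\widetilde M$ detects time reversal symmetry, and it equals $M$ if $S=S^T$. Let $\Pi$ be the orthogonal projection onto the multiples of the identity field. Set
\begin{equation}\label{g}
\g=\max_{x,y}\bigl\|\bigl((1-M+\Pi)^{-1}-1\bigr)_{xy}\bigr\|,\qquad
\widetilde\g=\max_{x,y}\bigl\|\bigl((1-\widetilde M)^{-1}-1\bigr)_{xy}\bigr\|,
\end{equation}
with the value $\infty$ if the inverse does not exist. For an irreducible aperiodic chain with $r=1$, we have $\g=\max_{x,y}|\sum_{j\ge1}((M^j)_{xy}-1/N)|$.

\begin{theorem}[Delocalization]\label{thm:deloc}
Suppose that $\g\le(\log N)^{-23}$. With very high probability, every normalized eigenvector $u$ of $U$ satisfies $\|u\|_\infty^2\lesssim(\log N)^{23}/N$.
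\end{theorem}

For the two universality results we distinguish two symmetry classes.
\begin{itemize}
\item[(O)] $S=S^T$ and $\g\lesssim(\log N)^{-150}$. In this case $\beta=1$.
\item[(U)] $\g+\widetilde\g\lesssim(\log N)^{-150}$. In this case $\beta=2$.
\end{itemize}
For $Y\subset V$ and $Z=V\setminus Y$, the \emph{scattering matrix} with leads at $Y$ is
\begin{equation}\label{SY}
S^Y=S_{YY}+S_{YZ}(D_Z^{-1}-S_{ZZ})^{-1}S_{ZY}.
\end{equation}

\begin{theorem}[Universal scattering]\label{thm:scat}
Assume {\rm(O)} or {\rm(U)}. For any deterministic sets $A\subset V$ of fixed cardinality, $S^A$ converges in law to the COE or the CUE, respectively, of size $r|A|$.
\end{theorem}

\begin{theorem}[Local spectral statistics]\label{thm:sine}
Assume {\rm(O)} or {\rm(U)}. Let $\mathsf L=\bigoplus_x\mathsf L_x1_r$ be deterministic, with $\mathsf L_x>0$, $\tr\mathsf L=1$, and $\|\mathsf L\|\to0$. Let $\mu$ be the point process of real roots $w$ of $\det(1-e^{\ii w\mathsf L}U)=0$, counted with the dimension of the kernel. Then $\mu$ converges in law to $\mathrm{Sine}_\beta$.
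\end{theorem}

For constant $\mathsf L$, the points of $\mu$ are the rescaled eigenphases of $U^*$.

\begin{remark}[Magnetic fields]\label{rem:magnetic}
Add a uniformly random magnetic potential to a graph satisfying (a) and (b). Then each directed edge carries its own phase, so that $r=1$ and $S=J\sigma$. We check in Section \ref{sec:graph} that (U) holds. The statistics are therefore those of the GUE.
\end{remark}

\begin{remark}[Assumptions on $S$]
Tanner's criterion is that the spectral gap of $M$ be much larger than $1/N$. Since $\|(1-M+\Pi)^{-1}\|\le1+N\g$, our condition keeps the nontrivial eigenvalues of $M$ at distance $\gg1/N$ from $1$. In the one-dimensional example of Remark \ref{rem:examples}, both criteria read $W^3\gg L$ up to logarithms. In general ours is stronger, and we do not prove Tanner's conjecture in its literal form. Some strengthening is to be expected, since nearly diagonal matrices $S$ on $\mathbb Z^3$ have diffusive classical dynamics but localized eigenvectors \cite{HJS}. Condition (a) is a version of the conductance criterion of Thouless \cite{Th}.

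We have not optimized the powers of $\log N$. Our results do not cover graphs of bounded degree. Nor do they cover Kirchhoff vertex conditions, whose backscattering amplitudes are not small.
\end{remark}

\subsection{Background}

Random matrix statistics on quantum graphs were observed numerically in \cite{KS}. The passage from sampling $k$ to averaging over phases is due to Barra and Gaspard \cite{BG}. Berkolaiko and Winn \cite{BW} compared the spectrum with the eigenphases of \eqref{U} when the lengths are nearly equal. Universality can fail, as it does for star graphs with Kirchhoff conditions \cite{BKe}. For well connected graphs it has been derived in the physics literature, by periodic orbit expansions \cite{BSW} and by supersymmetric methods, for the two-point function \cite{GA} and for higher correlations and scattering \cite{PW}. These derivations do not control their error terms. Rigorous results include quantum ergodicity for equi-transmitting expanders \cite{BrW}. We are not aware of an earlier proof of sine statistics for a deterministic sequence of quantum graphs with deterministic vertex conditions.

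The closest rigorous universality results concern Hermitian matrices. Bourgade and Huang \cite{BH} characterized the sine processes by loop equations, and this was used in \cite{HK} for Erd\H os--R\'enyi graphs of polylogarithmic degree. Random regular graphs are treated in \cite{BH,HHW} and, at fixed degree, in \cite{OA}. In these models the graph itself is random. On a fixed finite-dimensional geometry, delocalization and universality are known for random band matrices \cite{YY,ER,DYYY}, where all entries in the band are independent and the band width is at least a power of the system size. For the model \eqref{U}, our results allow an arbitrary geometry and a polylogarithmic width in dimensions two and higher, with one random variable per site.

\subsection{Overview of the proof}

Give every site an exponential clock. When the clock of $x$ rings, the entry $D_x$ jumps from $0$ to $e^{\ii\theta_x}$, and we say that $x$ is \emph{closed}. Open sites absorb waves, so their density plays the role of the imaginary part of the spectral parameter in \cite{HK}. We follow the scattering matrix on the open sites. As in \cite{HK}, we introduce a stopping time and estimate jump sizes, quadratic variations, and generator terms. No result of \cite{HK} is used.

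There are three main steps.
\begin{enumerate}
\item \emph{The local law.} After averaging over the new phase, one step of the flow acts on $M$ as a Schur complement. This leaves the entries of the classical Green function $(1-M)^{-1}$ unchanged, which is the cancellation that a characteristic flow is designed to produce. The fluctuation around this average is controlled by the Dirichlet form of $M$; see Lemma \ref{lem:energy}. This estimate does not see the geometry, and it allows us to close the bootstrap with only three observables.
\item \emph{Rotational invariance.} By the local law, the scattering matrix on a small set of sites has small entries and a rapidly mixing classical dynamics. In this regime we construct a Lyapunov function for tensors of scattering states. It shows that these states become Gaussian, which forces the scattering matrix to be invariant.
\item \emph{From scattering to spectrum.} The Cayley transform of $D_YS^Y$ is a corner of the Cayley transform of $U$. The large eigenvalues of a random corner give a lower bound on the counting function of $\mu$. This bound is an equality because the intensities agree.
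\end{enumerate}

Several ideas come from elsewhere. The analysis of Gaussian elimination in random order by matrix martingales was developed by Kyng and Sachdeva \cite{KySa} for graph Laplacians. For Haar unitaries, the projection \eqref{SY}, the corners of the Cayley transform, and their relation to the sine process appear in \cite{Ne,BO,BNN}. We also use P\'olya's characterization of the Gaussian law \cite{Po}, the M\"obius transformation that removes direct reflection \cite{Br}, and the sampling of an integral operator as in \cite{KG}.

\section{Local law and proof of Theorem \ref{thm:deloc}}\label{sec:ll}

In Sections \ref{sec:ll}--\ref{sec:energy} we allow $S$ to be any contraction. Definition \eqref{SY} means that if
\begin{equation}\label{amplitudes}
\uout=S\uin,\qquad\uin_x=e^{\ii\theta_x}\uout_x\quad(x\notin Y),
\end{equation}
then $\uout_Y=S^Y\uin_Y$. Hence $S^Y$ is a contraction, it is unitary or symmetric if $S$ is, and $(S^{Y'})^Y=S^Y$ for $Y\subset Y'$. The Schur complement formula gives
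\begin{equation}\label{corner}
\bigl((1-DS)^{-1}\bigr)_{YY}=(1-D_YS^Y)^{-1}.
\end{equation}
By Jensen's formula in a global phase, $\E\log|\det(1-DS)|=0$. Thus these inverses exist almost surely. In fixed dimension the determinant is bounded above, and so
\begin{equation}\label{tight}
(1-DS)^{-1}\text{ is tight, uniformly over all contractions $S$ of a fixed size.}
\end{equation}

Let $1_x$ be the field that equals $1_r$ at $x$ and vanishes elsewhere. For an operator $\Phi$ on fields, write $[\Phi]_{xy}=\langle1_x,\Phi1_y\rangle$. Then $[M^j]_{xy}$ is the sum over paths $x,x_1,\dots,x_{j-1},y$ of the nonnegative \emph{weights} $|S_{xx_1}\cdots S_{x_{j-1}y}|^2$. If $\Phi$ is a sum of powers of $M$, then $\|\Phi_{xy}\|\le[\Phi]_{xy}\le r\|\Phi_{xy}\|$.

If $1-M$ is invertible, we define the \emph{classical Green function} $\Gamma=\Gamma(S)=(1-M)^{-1}$. It equals $\sum_{j\ge0}M^j$, as one sees from $\|M\|\le1$ and monotone convergence of $(1-tM)^{-1}$ as $t\uparrow1$.

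\begin{theorem}[Local law]\label{thm:ll}
Let $S$ be a contraction on at most $N$ sites. Suppose that $\Gamma$ exists and that
\[
\max_{x,y}[\Gamma-1]_{xy}\le\epsilon\le(\log N)^{-22}.
\]
Then for every deterministic set $Y$, with very high probability,
\begin{align}
\max_{a,b\in Y}|S^Y_{ab}|^2&\le\epsilon(\log N)^6,\label{ll1}\\
\|\Gamma(S^Y)-\Gamma(S)_{YY}\|&\le\sqrt\epsilon\,(1+\epsilon|Y|)(\log N)^{11}.\label{ll2}
\end{align}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:deloc}]
Let $|z|=1-\eta$ and $t=|z|^2$. The contraction $zS$ has the Green function
\[
(1-tM)^{-1}=1+\frac t{1-t}\Pi+t\bigl(1-(1-t)M(1-tM)^{-1}\bigr)\bigl((1-M+\Pi)^{-1}-1\bigr).
\]
By \eqref{M}, $M$ does not increase the norm $\max_x\|f_x\|$, and therefore neither does $(1-t)M(1-tM)^{-1}$. So for $N\eta\ge(\log N)^{23}$, Theorem \ref{thm:ll} applies to $zS$ with $\epsilon=C(\g+1/(N\eta))$. Taking $Y=\{x,y\}$ in \eqref{corner} and \eqref{ll1}, we get with very high probability
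\[
\max_{x,y}\bigl|\bigl((1-zU)^{-1}-1\bigr)_{xy}\bigr|\lesssim(\log N)^3\Bigl(\g+\frac1{N\eta}\Bigr)^{1/2}.
\]
Take $\eta=(\log N)^{23}/N$. The resolvent is $N^2$-Lipschitz in $z$, so by a union bound over a net the estimate holds on the whole circle $|z|=1-\eta$. If $Uu=\lambda u$, choose $z=(1-\eta)\bar\lambda$. The spectral theorem gives, for every coordinate $i$,
\[
\frac{|u_i|^2}\eta\le\re\Bigl(\frac{1+zU}{1-zU}\Bigr)_{ii}\le2.\qedhere
\]
\end{proof}

\section{Bernoulli flow: Proof of Theorem \ref{thm:ll}}\label{sec:flow}

\subsection{Definition of the flow}

Only the order in which the clocks ring matters. We therefore close the sites outside $Y$ one at a time, in uniformly random order, and reveal each phase when its site is closed. When discussing a single step, we write $S,M,\Gamma$ for the current matrices on the open sites. A prime denotes their values after closing the site $y$ with phase $\theta$. Then
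\begin{equation}\label{step}
S'_{ab}=S_{ab}+\Delta_{ab},\qquad\Delta_{ab}=S_{ay}\Xi S_{yb},\qquad
\Xi=(e^{-\ii\theta}-S_{yy})^{-1}=\sum_{j\ge0}e^{\ii(j+1)\theta}S_{yy}^j.
\end{equation}
We only use this formula when $\|S_{yy}\|\le1/2$, so that $\|\Xi\|\le2$. Note that
\begin{equation}\label{Xi}
\E_\theta\Xi=0,\qquad1+\Xi S_{yy}=e^{-\ii\theta}\Xi.
\end{equation}
By orthogonality of the powers of $e^{\ii\theta}$,
\begin{equation}\label{Mhat}
\widehat M_{ab}:=\E_\theta M'_{ab}=M_{ab}+M_{ay}(1-M_{yy})^{-1}M_{yb}\qquad(a,b\ne y).
\end{equation}
Thus a path of $\widehat M$ is a path of $M$ with its visits to $y$ erased. In particular, $(1-\widehat M)^{-1}$ is the restriction of $\Gamma$ to the sites other than $y$. Define
\[
F(M)=\sum_{j\ge3}M^j=(1-M)^{-1}-1-M-M^2.
\]
Erasing visits can only shorten a path, so
\begin{equation}\label{monotone}
[F(\widehat M)]_{ab}\le[F(M)]_{ab}.
\end{equation}

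\subsection{Stopping time and martingale estimates}

Set $h=\epsilon(\log N)^6$. We stop the flow the first time that one of the bounds
\begin{equation}\label{stop}
[M]_{ab}\le h,\qquad[M^2]_{ab}\le\epsilon(\log N)^3,\qquad[F(M)]_{ab}\le2\epsilon
\end{equation}
fails for some open sites $a,b$. Initially all three left-hand sides are at most $\epsilon$.

Let $\xi=\xi(y,\theta)$ be a matrix, which may also depend on the past. We say that $\xi$ has \emph{type} $(\mathcal J,\mathcal Q,\mathcal B)$ if
\[
\|\xi\|\lesssim\mathcal J,\qquad
\Bigl\|\sum_y\E_\theta\xi^*\xi\Bigr\|+\Bigl\|\sum_y\E_\theta\xi\xi^*\Bigr\|\lesssim\mathcal Q,\qquad
\Bigl\|\sum_y\E_\theta\xi\Bigr\|\lesssim\mathcal B,
\]
where the sums run over the open sites outside $Y$. These three deterministic parameters control the jump size, the quadratic variation, and the generator term.

\begin{lemma}[Summing increments]\label{lem:sum}
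Suppose that at each step we are given an increment of type $(\mathcal J,\mathcal Q,\mathcal B)$, of dimensions $O(N)$. With very high probability, all partial sums have norm
\[
\lesssim\mathcal J(\log N)^{3/2}+\mathcal Q^{1/2}(\log N)^{5/4}+\mathcal B\log N.
\]
\end{lemma}

\begin{proof}
If $j$ sites remain to be closed, each is chosen with probability $1/j$. Hence the conditional means add up to $O(\mathcal B\log N)$. The centred increments form a martingale whose two predictable quadratic variations are $O(\mathcal Q\log N)$. The claim follows from the matrix Freedman inequality \cite[Corollary 1.3]{Tr}. It states that a $d_1\times d_2$ martingale starting at zero, with jumps at most $j_0$ and both predictable quadratic variations at most $q_0$ in norm, reaches norm $t$ with probability at most $(d_1+d_2)\exp(-\frac{t^2/2}{q_0+j_0t/3})$.
\end{proof}

For open sites $a,b$ we consider the increments
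\[
\xi_1=\Delta_{ab},\quad
\xi_2=(S'_{ac}S'_{cb}-S_{ac}S_{cb})_c,\quad
\xi_3=[F(M')-F(\widehat M)]_{ab},\quad
\xi_4=(\Gamma'-\Gamma)_{YY}.
\]
We regard $\xi_1$ and $\xi_2$ as column vectors. Quantities attached to a site are frozen when that site is closed. That is, we set $\xi_1,\xi_2,\xi_3$ to zero from the step at which $a$ or $b$ is closed, and likewise the coordinate $c$ of $\xi_2$ from the step at which $c$ is closed.

\begin{proposition}[Jump sizes, quadratic variations, and generator terms]\label{prop:types}
Suppose that \eqref{stop} holds before a step, and set $\Lambda=1+h|Y|$. Then $\Gamma'$ exists, and $\xi_1,\dots,\xi_4$ have the respective types
\[
(h,\epsilon(\log N)^3,0),\qquad(h,\epsilon,0),\qquad(h^{3/2},h^3,h^{3/2}),\qquad(h^{1/2}\Lambda,h\Lambda^2,h\Lambda).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:ll}]
Apply Lemma \ref{lem:sum} to the increments up to and including the step at which the flow is stopped, and take a union bound over $a,b$. Recall that $[M]_{ab}=|S_{ab}|^2$ and $[M^2]_{ab}=\sum_c|S_{ac}S_{cb}|^2$. Together with \eqref{monotone}, this shows that with very high probability, after each of these steps,
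\begin{align*}
[M]_{ab}^{1/2}&\lesssim\epsilon^{1/2}(\log N)^{11/4}+h(\log N)^{3/2}=o(h^{1/2}),\\
[M^2]_{ab}^{1/2}&\lesssim\epsilon^{1/2}(\log N)^{5/4}+h(\log N)^{3/2}=o\bigl(\epsilon^{1/2}(\log N)^{3/2}\bigr),\\
[F(M)]_{ab}&\le\epsilon+O\bigl(h^{3/2}(\log N)^{3/2}\bigr)=(1+o(1))\epsilon.
\end{align*}
Here we used $\epsilon\le(\log N)^{-22}$. Therefore \eqref{stop} never fails, and its first bound at the final time is \eqref{ll1}. Summing $\xi_4$ bounds the left-hand side of \eqref{ll2} by $O(h^{1/2}\Lambda(\log N)^{3/2})$, which proves \eqref{ll2}.
\end{proof}

\section{Energy estimates: Proof of Proposition \ref{prop:types}}\label{sec:energy}

Write $m_{ab}=|S_{ab}|^2$ and $K=\Gamma-1$. The row and column sums of $m$ are at most $r$. By \eqref{stop}, $m_{ab}\le h$ and $\|K_{ab}\|\lesssim h$. Let
\[
X=M'-\widehat M,
\]
extended by zero to the row and column $y$. Thus $\E_\theta X=0$. For a field $g$, let $\|g\|_p$ be the $\ell^p$ norm of $(|g_x|)_x$, and define
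\[
\|g\|_\star=\|g\|_1+h^{-1/2}\|g\|_2,\qquad
e_y(g)=\sup_\theta\|Xg\|_\star,\qquad e_y^*(g)=\sup_\theta\|X^*g\|_\star.
\]

\subsection{The fluctuation is controlled by the Dirichlet form}

\begin{lemma}[Energy estimate]\label{lem:energy}
For every field $g$ and every site $a$,
\begin{align}
\sum_ye_y(g)^2&\lesssim\re\langle g,(1-M)g\rangle,\label{en1}\\
e_y(g)^2&\lesssim\sum_cm_{yc}|g_c|^2\lesssim\min\{\|g\|_\infty^2,h\|g\|_2^2\},\label{en2}\\
\sum_y\sup_\theta|(Xg)_a|^2&\lesssim h\|g\|_\infty^2.\label{en3}
\end{align}
The same bounds hold for $X^*$ and $e_y^*$, with $m_{cy}$ in place of $m_{yc}$.
\end{lemma}

\begin{proof}
Let $H=SgS^*-g$. Order the sites so that $y$ is last, and set $q=(S_{ay}\Xi)_{a\ne y}$ and $\Theta=(1\;\;q)$. By \eqref{Xi}, $\Theta S=(S'\;\;e^{-\ii\theta}q)$. The two terms $qg_yq^*$ cancel in $\Theta H\Theta^*$, which leaves the identity
\[
S'gS'^*-g=\Theta H\Theta^*
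\]
on the sites other than $y$. Take its diagonal block at $a$ and subtract the expectation over $\theta$. This gives
\begin{equation}\label{pointwise}
|(Xg)_a|\lesssim m_{ay}^{1/2}(|H_{ay}|+|H_{ya}|)+m_{ay}|H_{yy}|.
\end{equation}
By the Cauchy--Schwarz inequality and $m_{ay}\le h$, it follows that
\begin{equation}\label{eH}
e_y(g)^2\lesssim\sum_a(|H_{ay}|^2+|H_{ya}|^2).
\end{equation}
Now \eqref{en1} follows from
\[
|H|^2=|SgS^*|^2+|g|^2-2\re\langle g,Mg\rangle\le2\re\langle g,(1-M)g\rangle.
\]
Since $Xg$ does not depend on $g_y$, we may assume $g_y=0$ when proving \eqref{en2}. Then column $y$ of $H$ is $Sg(S_{y\cdot})^*$ and row $y$ is $S_{y\cdot}gS^*$. So \eqref{en2} follows from \eqref{eH} and $\|S\|\le1$. The bound \eqref{en3} follows from \eqref{pointwise} and $\|H\|\le2\|g\|_\infty$. For the adjoint statements, replace $(S,\theta)$ by $(S^*,-\theta)$.
\end{proof}

From $\Gamma=1+K$ and \eqref{en2} we obtain, for all fields $\phi,\chi$,
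\begin{equation}\label{contract}
|\langle\phi,\Gamma\chi\rangle|\lesssim h\|\phi\|_\star\|\chi\|_\star,\qquad
\|X\Gamma\phi\|_\star\lesssim h\|\phi\|_\star.
\end{equation}
Since $h\to0$, the resolvent expansion converges. Hence $\Gamma'$ exists, and on the sites other than $y$,
\begin{equation}\label{expansion}
\Gamma'=\sum_{j\ge0}\Gamma(X\Gamma)^j.
\end{equation}

\subsection{Estimates for $\xi_1$ and $\xi_2$}

Both increments contain only positive powers of $e^{\ii\theta}$, so they have mean zero. We have $|\Delta_{ab}|^2\lesssim m_{ay}m_{yb}\le h^2$. Moreover, $\sum_y\E_\theta|\Delta_{ab}|^2$ is a sum of weights of distinct paths $a,y,\dots,y,b$. It is therefore at most $[M^2+F(M)]_{ab}\lesssim\epsilon(\log N)^3$.

The coordinate $c$ of $\xi_2$ is $\Delta_{ac}S_{cb}+S_{ac}\Delta_{cb}+\Delta_{ac}\Delta_{cb}$, and hence $|\xi_2|^2\lesssim h^2$. In $\sum_y\E_\theta|\xi_2|^2$, each of the first two terms produces weights of distinct paths of length at least three. Consequently
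\[
\sum_y\E_\theta|\xi_2|^2\lesssim[F(M)]_{ab}+\sum_{y,c}m_{ay}m_{yc}m_{cy}m_{yb}\lesssim\epsilon+h^2\lesssim\epsilon.
\]

\subsection{Estimates for $\xi_3$}

Write $f=\Gamma^*1_a=1_a+f^\circ$ and $g=\Gamma1_b=1_b+g^\circ$, so that $\|f^\circ\|_\infty+\|g^\circ\|_\infty\lesssim h$. We have $(1-M)g^\circ=M1_b$ and $\|M1_b\|_1\lesssim1$. Thus Lemma \ref{lem:energy} yields
\begin{equation}\label{energies}
\sum_ye_y(g^\circ)^2\lesssim h,\qquad e_y(1_b)^2\lesssim m_{yb},\qquad\sum_ye_y(g)^2\lesssim1.
\end{equation}
The corresponding bounds hold for $e_y^*$ applied to $f^\circ$, $1_a$, and $f$. By \eqref{expansion},
\[
F(M')-F(\widehat M)=\sum_{j\ge1}\Gamma(X\Gamma)^j-X-\widehat MX-X\widehat M-X^2.
\]
Using \eqref{contract}, we split $\xi_3=\mathcal E_1+\mathcal E_2+\mathcal E_3$, where
\begin{align*}
\mathcal E_1&=\langle f^\circ,Xg^\circ\rangle+\langle1_a,X(g^\circ-\widehat M1_b)\rangle+\langle X^*(f^\circ-\widehat M^*1_a),1_b\rangle,\\
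\mathcal E_2&=\langle X^*1_a,KX1_b\rangle,\\
|\mathcal E_3|&\lesssim h\,e_y^*(f^\circ)e_y(g)+h\,e_y^*(1_a)e_y(g^\circ)+h^2e_y^*(f)e_y(g).
\end{align*}
It suffices to show that each term satisfies
\begin{equation}\label{goal}
\sum_y\sup_\theta|\mathcal E_i|^2\lesssim h^3,\qquad\Bigl|\sum_y\E_\theta\mathcal E_i\Bigr|\lesssim h^{3/2},
\end{equation}
where $y$ runs over an arbitrary set of open sites other than $a,b$.

For $\mathcal E_3$, the Cauchy--Schwarz inequality and \eqref{energies} give $\sum_y\sup_\theta|\mathcal E_3|\lesssim h^{3/2}$. This implies \eqref{goal}.

The term $\mathcal E_1$ has mean zero. Its first summand is $O(h\,e_y(g^\circ))$, and the squares add up to $O(h^3)$. In the second summand, \eqref{Mhat} gives $\|(\widehat M-M)1_b\|_\infty\lesssim hm_{yb}$ away from $y$. By \eqref{en2}, replacing $\widehat M$ by $M$ therefore causes an error $O(hm_{yb})$, and the squares again add up to $O(h^3)$. The field $g^\circ-M1_b$ does not depend on $y$ and has sup norm $O(h)$, so \eqref{en3} gives the required bound. The third summand is handled by the adjoint estimates.

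For $\mathcal E_2$, we have $|\mathcal E_2|\lesssim h(m_{ay}m_{yb})^{1/2}$, which gives the first bound in \eqref{goal}. The second requires a cancellation in the sum over $y$. For $c,c'\ne y$,
\begin{align*}
(X^*1_a)_c&=\Delta_{ac}^*S_{ac}+S_{ac}^*\Delta_{ac}+O(m_{ay}m_{yc}),\\
(X1_b)_{c'}&=\Delta_{c'b}S_{c'b}^*+S_{c'b}\Delta_{c'b}^*+O(m_{c'y}m_{yb}).
\end{align*}
The error terms have $\ell^1$ norms $O(m_{ay})$ and $O(m_{yb})$. Their total contribution is $\lesssim h^{3/2}\sum_y(m_{ay}m_{yb})^{1/2}\lesssim h^{3/2}$. Write out the channel indices in the main terms. Their contribution to $\sum_y\E_\theta\mathcal E_2$ becomes a bounded number of scalar sums of the form
\begin{equation}\label{scalar}
\sum_{c,c'}\alpha_c\,k_{cc'}\,\alpha'_{c'}\sum_ys_{yc}\,v_y\,s'_{c'y}.
\end{equation}
Here $|\alpha_c|^2\le m_{ac}$, $|\alpha'_{c'}|^2\le m_{c'b}$, and $|k_{cc'}|\lesssim h$. The factor $v_y$ is the expectation of an entry of $S_{ay}\Xi$ times an entry of $\Xi S_{yb}$, possibly conjugated, so that $\|v\|_2\lesssim h^{1/2}$. Each of $s$ and $s'$ is a channel component of $S$ or $\overline S$ with its diagonal removed, and has norm at most $2$. Hence the inner sum in \eqref{scalar}, viewed as a matrix in $(c,c')$, has Hilbert--Schmidt norm $O(h^{1/2})$. The matrix $(\alpha_ck_{cc'}\alpha'_{c'})$ has Hilbert--Schmidt norm $O(h)$. So \eqref{scalar} is $O(h^{3/2})$, which proves \eqref{goal}.

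\subsection{Estimates for $\xi_4$}

Let $\chi$ be a field supported in $Y$. By \eqref{en1},
\[
\sum_ye_y(\Gamma\chi)^2\lesssim|\langle\Gamma\chi,\chi\rangle|\lesssim\Lambda\|\chi\|_2^2.
\]
By \eqref{contract} and \eqref{expansion}, $\xi_4\chi$ is the restriction to $Y$ of $\Gamma\psi$, for a field $\psi$ with $\|\psi\|_\star\lesssim e_y(\Gamma\chi)$. Thus
\[
\|\xi_4\chi\|_2\lesssim\|\psi\|_2+|Y|^{1/2}h\|\psi\|_1\lesssim(h\Lambda)^{1/2}e_y(\Gamma\chi).
\]
Together with the adjoint estimates, this bounds the jump size and the quadratic variation. The term $j=1$ of \eqref{expansion} has mean zero. Therefore, for $\phi$ supported in $Y$,
\[
\sum_y|\E_\theta\langle\phi,\xi_4\chi\rangle|\lesssim h\sum_ye_y^*(\Gamma^*\phi)e_y(\Gamma\chi)\lesssim h\Lambda\|\phi\|_2\|\chi\|_2.
\]
This completes the proof of Proposition \ref{prop:types}.\qed

\section{Scattering matrices on small sets}\label{sec:small}

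From now on $S$ is unitary and satisfies (O) or (U). We call a unitary matrix on $n$ sites \emph{mixing} if its entries and its operators $M,\Pi,\widetilde M$ satisfy
\[
\max_{a,b}|S_{ab}|\le n^{-3/8},\qquad\|M-\Pi\|\le n^{-1/4},\qquad\text{and, in case (U),}\quad\|\widetilde M\|\le n^{-1/4}.
\]
By iterating the local law we reach sets of bounded size.

\begin{proposition}\label{prop:mixing}
There is a constant $n_0$ such that, for large $N$ and every set $Y$ with $n_0\le|Y|\le\log N$, the matrix $S^Y$ is mixing with probability at least $1-3|Y|^{-4}$.
\end{proposition}

Write $\Pi_{xy}=\Pi_0/N$, where $\Pi_0$ is the orthogonal projection onto $\C1_r$.

\begin{lemma}[Green function with absorption]\label{lem:absorb}
Let $Z$ be a nonempty set of sites with $|Z|\g\le1/10$. Then the restriction of $1-M$ to $V\setminus Z$ is invertible, and its inverse has blocks $\delta_{xy}+\Pi_0/|Z|+O(\g)$. The same holds with $(M,\Pi_0,\g)$ replaced by $(\widetilde M,0,\widetilde\g)$.
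\end{lemma}

\begin{proof}
Let $\phi$ be supported at a site $y\notin Z$. For $\psi$ supported in $Z$, set
\[
\rho=\bigl((1-M+\Pi)^{-1}-1\bigr)(\phi+\psi),\qquad
z=\frac1{|Z|}\Pi_0\Bigl(\phi_y-\sum_{a\in Z}\rho_a\Bigr).
\]
The affine map $\psi\mapsto(-z-\rho_a)_{a\in Z}$ has Lipschitz constant at most $2|Z|\g$ in $\ell^1$. It therefore has a fixed point, which satisfies $\|\psi\|_1\lesssim|\phi_y|$ and $\|\rho\|_\infty\lesssim\g|\phi_y|$. At the fixed point $\Pi(\phi+\psi)=0$. Hence the field $u_x=\phi_x+\psi_x+\rho_x+z$ solves $(1-M)u=\phi+\psi$ and vanishes on $Z$. Outside $Z$ it equals $\phi_x+\Pi_0\phi_y/|Z|+O(\g|\phi_y|)$. The proof for $\widetilde M$ is the same, with $z=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mixing}]
Let $\g_*=\g$ in case (O) and $\g_*=\g+\widetilde\g$ in case (U). We first show that, for any unitary $S$ on $N$ sites and any set $Y$ of size $n$,
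\begin{equation}\label{round}
n\ge(\log N)^{50},\quad\g_*\le n^{-4/3}\quad\Longrightarrow\quad S^Y\text{ is mixing with very high probability.}
\end{equation}
Split $Y$ into four parts of nearly equal size. Let $Y'$ be the union of two of them, and let $Z=Y\setminus Y'$. The corner $(S^Y)_{Y'Y'}$ is the scattering matrix on $Y'$ of the restriction of $S$ to $V\setminus Z$. By Lemma \ref{lem:absorb}, Theorem \ref{thm:ll} applies to this contraction with $\epsilon=C/n$.

The bound \eqref{ll1} gives $|S^Y_{ab}|^2\le n^{-3/4}$ for $a,b\in Y'$. By \eqref{ll2}, the Green function of the corner differs in norm from $(\delta_{ab}+\Pi_0/|Z|)_{a,b\in Y'}$ by
\[
O\bigl(n^{-1/2}(\log N)^{11}+n\g_*\bigr)=o(n^{-1/4}).
\]
The inverse of the latter operator is $(\delta_{ab}-\Pi_0/n)_{a,b\in Y'}$, which has norm at most one. So the $Y'\times Y'$ corner of $M(S^Y)-\Pi$ has norm $o(n^{-1/4})$. The six choices of $Y'$ cover the whole matrix, which proves \eqref{round} in case (O).

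In case (U) we apply the same argument to $S\oplus S^T$, with $2r$ channels per site. Its scattering matrix is $S^Y\oplus(S^Y)^T$, and its operator $M$ is $M\oplus\widetilde M\oplus\widetilde M^T\oplus M^T$. Lemma \ref{lem:absorb} applies to each summand, and we obtain the bound on $\widetilde M(S^Y)$ as well.

Next, a mixing matrix on $n\ge n_0$ sites has $\g_*\lesssim n^{-3/4}$. Indeed, for $T=M-\Pi$ or $T=\widetilde M$ we have $(1-T)^{-1}-1=T+T(1-T)^{-1}T$. The entries of $T$ and the squared $\ell^2$ norms of its rows and columns are $O(n^{-3/4})$.

Now let $n_j=|Y|^{2^j}$, and let $j_*$ be the first index with $n_{j_*}\ge(\log N)^{50}$. Choose sets $Y=Y_0\subset\dots\subset Y_{j_*}$ of sizes $n_j$. Since $n_{j_*}\le(\log N)^{100}$, \eqref{round} shows that $S^{Y_{j_*}}$ is mixing with probability at least $1-N^{-2}$. If $S^{Y_{j+1}}$ is mixing, then its parameter $\g_*$ is $O(n_j^{-3/2})$. For $|Y|$ large enough we may apply \eqref{round} to it conditionally, with $n_{j+1}$ in place of $N$. Thus $S^{Y_j}$ is mixing with conditional probability at least $1-n_{j+1}^{-2}$. The failure probabilities add up to at most $3|Y|^{-4}$.
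\end{proof}

\section{Universal scattering: Proof of Theorem \ref{thm:scat}}\label{sec:scat}

Throughout this section the sites of $A$ are never closed.

\subsection{Scattering states}

We use the one-step notation of Section \ref{sec:flow}, and now write $Y$ for the current set of open sites. A \emph{wave} of \emph{kind} $T\in\{S,S^T,S^*,\overline S\}$ is a row vector $\tau=(\tau_a)_{a\in Y}$, with $\tau_a\in\C^r$, which is updated at each step by
\begin{equation}\label{wave}
\tau_a'=\tau_a+\tau_y\Xi_TT_{ya},\qquad\Xi_T=(e^{\mp\ii\theta}-T_{yy})^{-1}.
\end{equation}
The upper sign applies to $S,S^T$ and the lower sign to $S^*,\overline S$. In case (O) we identify the kinds $S^T=S$ and $S^*=\overline S$.

A wave of kind $S$ is a linear functional $\tau\uin_Y$ on the solutions of \eqref{amplitudes}, and \eqref{wave} restricts it to the solutions with $y$ closed. In terms of $\uout_Y$, the same functional is given by $\tau S^*$. It follows that for any wave of kind $T$, the \emph{flip} $\tau^\flat=\tau T^*$ is a wave of kind $T^*$. Also, $\bar\tau$ is a wave of kind $\overline T$. Two waves of the same kind satisfy
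\begin{equation}\label{pairing}
\tau'\rho'^*=\tau\rho^*+\tau_y\Xi_T(\rho^\flat_y)^*+\tau_y^\flat\Xi_T^*\rho_y^*.
\end{equation}
To see this, expand the left-hand side and use $TT^*=1$. The only other term is
\[
\tau_y\bigl(\Xi_T\Xi_T^*-(1+\Xi_TT_{yy})(1+\Xi_TT_{yy})^*\bigr)\rho_y^*,
\]
and it vanishes by \eqref{Xi}.

For a closed site $x$, let $u_x=e^{\ii\theta_x/2}\uout_x$, and define the matrix $\tau^x$ by $u_x=\tau^x\uin_Y$. Its $r$ rows are waves of kind $S$. For a set $B$ of closed sites, let $\tau^B$ be the matrices $\tau^x$, $x\in B$, stacked on top of each other. Let $E$ be the diagonal matrix equal to $1$ on $Y$ and to $e^{\ii\theta_x/2}$ at $x\in B$. Define
\[
\Sigma=ES^{Y\cup B}E,\qquad G=(1-\Sigma_{BB})^{-1}.
\]
Then $(\uout_Y,u_B)=\Sigma(\uin_Y,u_B)$. Solving this relation and its inverse for $u_B$ gives
\begin{equation}\label{tauB}
\tau^B=G\Sigma_{BY},\qquad(\tau^B)^\flat=(\Sigma_{YB}G)^*,\qquad S^Y=\Sigma_{YY}+\Sigma_{YB}G\Sigma_{BY}.
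\end{equation}
In case (O), $\Sigma$ is symmetric, and so $(\tau^x)^\flat=\overline{\tau^x}$.

\subsection{A Lyapunov function for tensors}

Fix $p\ge1$. Let $\kappa$ be a finite linear combination of tensor products of $p$ waves. We refer to the $p$ factors as \emph{legs}, and require each leg to have the same kind in all terms. A \emph{diagram} $\dg$ prescribes the following operations.
\begin{itemize}
\item Some legs are flipped.
\item Some disjoint pairs of legs, of conjugate kinds after flipping, are contracted over sites and channels. These pairs are \emph{caps}.
\item The other legs are partitioned into single legs, called \emph{free}, and \emph{clusters} of at least two legs. The legs of a cluster are restricted to a common site, which ranges over $Y\setminus A$. Their channel indices are not restricted.
\end{itemize}
Let $\kappa_\dg$ be the resulting array and $|\kappa_\dg|$ its Euclidean norm. Define $\rk\dg=\sum_{\mathcal C}(|\mathcal C|-1)$, where the sum is over clusters. With $n=|Y|$, set
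\[
\mathcal W=\sum_\dg\omega^{\rk\dg}|\kappa_\dg|^2,\qquad\omega=n^{1/2}.
\]
In particular $|\kappa|^2\le\mathcal W$.

\begin{lemma}[Generator estimate for tensors]\label{lem:tensor}
Suppose that the current matrix is mixing, and that $n\ge\max\{n_0,2|A|\}$. Close a uniformly chosen site of $Y\setminus A$. Then $\E\mathcal W'\le(1+Cn^{-9/8})\mathcal W$, where $C$ depends only on $p$, $r$, and $|A|$.
\end{lemma}

\begin{proof}
The weight $\omega$ decreases during the step. It therefore suffices to prove for each diagram that
\begin{equation}\label{tensorgoal}
\sum_{y\in Y\setminus A}\bigl(\E_\theta|\kappa'_\dg|^2-|\kappa_\dg|^2\bigr)\le Cn^{-1/8}w,\qquad w=\omega^{-\rk\dg}\mathcal W.
\end{equation}
Let $\delta=n^{-3/8}$. For a leg of kind $T$, put $t_{ya}=\Xi_TT_{ya}$ if $a\ne y$, and $t_{yy}=0$. The quantities $\sup_\theta|t_{ya}|$ are $O(\delta)$, and their squares have bounded row and column sums.

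We view $|\kappa'_\dg|^2$ as a pairing of two copies of $\kappa$, which we call the two \emph{sides}. As it is a sum of squares, we may bound it from above by allowing clusters to occupy the site $y$ too, with $\tau'_y=\tau_y$. We insert \eqref{wave} for each leg in a cluster. We insert \eqref{pairing} for each cap, and for each free leg, which pairs the two sides. Apart from $|\kappa_\dg|^2$, each resulting term contains one or more of the following \emph{moves}.
\begin{itemize}
\item A free leg is evaluated at $y$ on both sides, and is flipped on one of them.
\item On one side, both legs of a cap are evaluated at $y$, and one of them is flipped.
\item On one side, a leg of a cluster at $a$ is evaluated at $y$ and multiplied by $t_{ya}$. We call this a \emph{jump}.
\end{itemize}
Each move carries one factor $\Xi_T$ or its conjugate. So terms with exactly one move have mean zero.

Call a side \emph{active} if some of its legs are evaluated at $y$. On an active side, let $\mathsf s$, $\mathsf c$, and $\mathsf j$ be the numbers of moved free legs, moved caps, and jumps. Let $\mathsf f$ be the number of clusters all of whose legs jump. Collect the moved legs into one new part of the partition. This defines a diagram of rank $\rk\dg+\mathsf s+2\mathsf c+\mathsf f-1$. The side depends only on the slice $\kappa(y)$ of the corresponding array in which the new part is at $y$. Hence
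\begin{equation}\label{slice}
\sum_y|\kappa(y)|^2\le\omega^{1-\mathsf s-2\mathsf c-\mathsf f}\,w.
\end{equation}

\emph{Both sides are active.} For fixed $y$, multiplication by the factors $t_{ya}$ has norm $O(\delta^{\mathsf j-\mathsf f})$. Indeed, each cluster that jumps completely uses one factor for the sum over its site. By \eqref{slice} and the Cauchy--Schwarz inequality in $y$, the term is bounded by $Cw$ times the product over the two sides of
\[
\delta^{\mathsf j-\mathsf f}\omega^{(1-\mathsf s-2\mathsf c-\mathsf f)/2}.
\]
If $\mathsf s=\mathsf c=\mathsf f=0$, then $\mathsf j\ge1$ and this factor is at most $\delta\omega^{1/2}=n^{-1/8}$. If $\mathsf s=1$ and $\mathsf c=\mathsf j=0$, it equals one. In all other cases it is at most $n^{-1/4}$, because $\mathsf j\ge2\mathsf f$. If the factor equals one on both sides, then the term has exactly one move. So all these terms obey \eqref{tensorgoal}.

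\emph{One side is active.} Then $\mathsf s=0$. The term is the scalar product of $\kappa_\dg$ with a linear image of the family $(\kappa(y))_y$. If this linear map has norm $\mathcal N$, then the term is at most $\mathcal N\omega^{(1-2\mathsf c-\mathsf f)/2}w$. We may assume that there are at least two moves.
\begin{itemize}
\item If $\mathsf j=0$, then $\mathsf c\ge2$ and $\mathcal N\lesssim n^{1/2}$. The term is $O(n^{-1/4}w)$.
\item If $\mathsf j\ge1$ and $\mathsf f=0$, then the Cauchy--Schwarz inequality in $y$ gives $\mathcal N\lesssim\delta^{\mathsf j-1}$. Since $\mathsf c\ge1$ or $\mathsf j\ge2$, the term is $O(n^{-1/8}w)$.
\item If $\mathsf f\ge1$, we use the Schur test. The sum of the absolute values of the kernel over $y$ is $O(\delta^{\mathsf j-2})$, and its sum over the sites of the completely jumping clusters is $O(1)$. Thus $\mathcal N\lesssim\delta^{(\mathsf j-2)/2}$. The term is $O(n^{-3/16}w)$ unless $\mathsf j=2$ and $\mathsf c=0$.
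\end{itemize}

It remains to treat the case in which one cluster with two legs, of kinds $T_1,T_2$, jumps completely and nothing else moves. If the kinds have the same sign in \eqref{wave}, then $\E_\theta\Xi_{T_1}\otimes\Xi_{T_2}=0$. Otherwise this expectation is $1+O(\delta^2)$. Up to an error of norm $O(\delta^2)$, the kernel is then $((T_1)_{ya}\otimes(T_2)_{ya})_{y,a\in Y\setminus A}$.

If the kinds are not conjugate, we are in case (U). The kernel is a restriction of $\widetilde M$ or $\widetilde M^T$, so its norm is at most $n^{-1/4}$. If the kinds are conjugate, it is a restriction of $M$ or $M^T$, and we may replace it by $\Pi$ at a cost of $n^{-1/4}w$. The contribution of $\Pi$ is $(nr)^{-1}$ times the squared norm of the contraction of the two legs over $Y\setminus A$. This contraction is a cap minus the contraction over $A$. The latter is bounded by a constant times the norm of the array in which both legs are free. Both diagrams have rank $\rk\dg-1$, so the contribution is $O(\omega w/n)$. This proves \eqref{tensorgoal}.
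\end{proof}

\subsection{Rotational invariance}

Let $L=\lfloor\frac12\log N\rfloor$, and choose disjoint sets $\mathcal X$ and $Y_L\supset A$, both of size $L$. Fix $k\ge2$, and let $B$ consist of $k$ independent uniform samples from $\mathcal X$. They are distinct with probability $1-o(1)$. Let $\mathsf G$ be the group $\mathrm O(kr)$ in case (O) and $\mathrm U(kr)$ in case (U). It acts on the channels of $B$. Let $\Sigma^A=ES^{A\cup B}E$ be the matrix $\Sigma$ for $Y=A$.

\begin{proposition}\label{prop:invariance}
Every subsequential limit law of $\Sigma^A$ is invariant under conjugation by $\mathsf G$.
\end{proposition}

\begin{proof}
Fix a large $n$. Starting from $Y_L$, run the flow through sets $Y_j\supset A$ of size $j$, down to $j=n$. Let $\Omega$ be the event that $S^{Y_j}$ is mixing for $n\le j\le L$, and that $S^{Y_L\cup\{x,x'\}}$ is mixing for all $x,x'\in\mathcal X$. The sets are independent of the phases, so Proposition \ref{prop:mixing} gives $\P(\Omega^c)\lesssim n^{-3}+L^{-2}$.

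\emph{Step 1: moments.} Let $\boldsymbol\tau$ be the stack of the matrices $\tau^x$ for $k$ independent samples $x$, and let $\E_{\mathcal X}$ denote the average over these samples only. Fix $O\in\mathsf G$. Consider a tensor product $\mathcal T(\boldsymbol\tau)$ of $p$ rows of $\boldsymbol\tau$, with repetitions allowed and some rows conjugated. Set
\[
\kappa=\E_{\mathcal X}\bigl[\mathcal T(\boldsymbol\tau)-\mathcal T(O\boldsymbol\tau)\bigr].
\]
We estimate $\mathcal W$ at the initial time. Let $\delta=L^{-3/8}$. If all $S^{Y_L\cup\{x,x'\}}$ are mixing, then \eqref{tauB} gives
\[
|\tau^x_a|+|(\tau^x)^\flat_a|\lesssim\delta,\qquad\tau^x(\tau^{x'})^*=\delta_{xx'}1_r+O(\delta).
\]
Write $|\kappa_\dg|^2$ as an average over two independent $k$-tuples. Each cap contributes a factor $O(1)$, and each cluster $\mathcal C$ a factor $O(\delta^{2(|\mathcal C|-1)})$. Each free leg contributes $O(\delta)$ if the tuples are disjoint and $O(1)$ otherwise. The tuples intersect with probability $O(1/L)$. Hence every diagram with a cluster or a free leg contributes $O(L^{-1/4})$ to $\mathcal W$.

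Every cap is an entry of $\boldsymbol\tau\boldsymbol\tau^*$ in the first term of $\kappa$, and the same entry of $O\boldsymbol\tau\boldsymbol\tau^*O^*$ in the second. In case (O) this uses that $O$ is real and $\boldsymbol\tau^\flat=\overline{\boldsymbol\tau}$. For distinct samples both matrices equal $1+O(\delta)$. So a diagram consisting of caps alone has $\kappa_\dg=O(\delta)$. We conclude that initially $\mathcal W\lesssim L^{-1/4}$.

Apply Lemma \ref{lem:tensor} until the first time that the matrix is not mixing. Since $\prod_j(1+Cj^{-9/8})<\infty$, at time $n$ we have $\E[\mathbf 1_\Omega|\kappa|^2]\lesssim L^{-1/4}$. Thus, on $\Omega$, corresponding moments of $\boldsymbol\tau$ and $O\boldsymbol\tau$ under $\E_{\mathcal X}$ differ by $o(1)$ in probability.

\emph{Step 2: laws.} At time $n$, we regard $\tau^x$ as a real vector of fixed dimension. By \eqref{pairing}, $|\tau^x|^2$ is a martingale up to the stopping time above. Hence $\mathbf 1_\Omega\E_{\mathcal X}|\tau^x|^2$ has bounded expectation and is tight.

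Choose $O$ so that the first block of $O\boldsymbol\tau$ is $(\tau^{x_1}+\tau^{x_2})/\sqrt2$. Its cumulants of order $j$ are those of $\tau^x$ multiplied by $2^{1-j/2}$. By Step 1 and induction on $j$, all moments of $\tau^x$ are tight on $\Omega$, and all cumulants of order $j\ne2$ tend to zero. Now let $O\in\mathsf G$ be arbitrary. By the method of moments, $\boldsymbol\tau$ and $O\boldsymbol\tau$ are asymptotically centred Gaussian under $\E_{\mathcal X}$, with the same tight covariance. Therefore the bounded Lipschitz distance between their laws tends to zero in probability on $\Omega$.

\emph{Step 3: closing the remaining sites.} Let $(\tau,G)$ denote $(\tau^B,G)$ for $Y=A$, and let $(\boldsymbol\tau,G_n)$ denote the same pair for $Y=Y_n$. By block inversion and \eqref{tauB},
\begin{equation}\label{transport}
\tau=\boldsymbol\tau R_1,\qquad G=G_n+\boldsymbol\tau R_2S^{Y_n}\boldsymbol\tau^*.
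\end{equation}
Here $R_2=(D_Z^{-1}-S^{Y_n}_{ZZ})^{-1}$ on $Z=Y_n\setminus A$, extended by zero, and $R_1=(1+R_2S^{Y_n})_{Y_nA}$. These matrices do not depend on $B$. They are tight by \eqref{tight}, and so are $\tau$ and $G$. Moreover, $S^{Y_n\cup B}$ is mixing with probability $1-O(n^{-4})$, in which case $G_n=1+O(n^{-3/8})$.

Let $\Phi$ be a bounded Lipschitz function. Replacing $G_n$ by $1$ in \eqref{transport} and using Step 2, we obtain
\[
\limsup_{N\to\infty}\bigl|\E\Phi(S^A,\tau,G)-\E\Phi(S^A,O\tau,OGO^*)\bigr|\lesssim n^{-3/8}.
\]
The left-hand side does not depend on $n$, and so it vanishes. Finally, \eqref{tauB} gives
\[
\Sigma^A=\begin{pmatrix}S^A-S^A\tau^*G^{-1}\tau&S^A\tau^*G^{-1}\\G^{-1}\tau&1-G^{-1}\end{pmatrix}.
\]
Since $\|G^{-1}\|\le2$, this is a continuous function of $(S^A,\tau,G)$. Replacing $(\tau,G)$ by $(O\tau,OGO^*)$ conjugates it by $O$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scat}]
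Fix $k\ge\max\{n_0,|A|\}$, and let $(\mathsf S,\Sigma)$ be a subsequential limit in law of $(S^A,\Sigma^A)$. By \eqref{tauB} and the tightness of $G$,
\begin{equation}\label{closeB}
\mathsf S=\Sigma_{AA}+\Sigma_{AB}(1-\Sigma_{BB})^{-1}\Sigma_{BA}.
\end{equation}
The matrix $S^{A\cup B}$ is independent of the phases on $B$. So the law of $\Sigma$ is invariant under $\Sigma\mapsto e^{\ii tP}\Sigma e^{\ii tP}$, where $P$ is the projection onto one site of $B$. By Proposition \ref{prop:invariance}, the same holds for all $\mathsf G$-conjugates of $P$. These span the real symmetric matrices on $B$ in case (O), and the Hermitian matrices in case (U).

The symmetries of a law form a closed group, and we have just found generators of its Lie algebra. It follows that in case (U) the law is invariant under $\Sigma\mapsto O_1\Sigma O_2$ for all $O_1,O_2\in\mathrm U(kr)$. In case (O) the same holds with $O_2=O_1^T$. We call this the \emph{$B$-action}. It fixes $\alpha=\Sigma_{AA}$.

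By Proposition \ref{prop:mixing}, $\|\alpha\|\lesssim k^{-3/8}$ with probability $1-O(k^{-4})$. Take $k$ large and condition on such an $\alpha$. On $A$, make the change of amplitudes
\[
(\uin,\uout)\mapsto\bigl((1-\alpha^*\alpha)^{-1/2}(\uin-\alpha^*\uout),\ (1-\alpha\alpha^*)^{-1/2}(\uout-\alpha\uin)\bigr),
\]
which preserves $|\uin|^2-|\uout|^2$. On scattering matrices it acts by
\[
\phi_\alpha(T)=-\alpha+(1-\alpha\alpha^*)^{1/2}\,T(1-\alpha^*T)^{-1}(1-\alpha^*\alpha)^{1/2},
\]
where $\alpha$ is extended by zero if necessary. The map $\phi_\alpha$ preserves unitarity, and it preserves symmetry in case (O). Since it leaves the amplitudes on $B$ untouched, it commutes with the $B$-action and with the operation \eqref{closeB}. Moreover, $\phi_\alpha(\Sigma)_{AA}=0$.

The $B$-action is transitive on the unitary matrices, symmetric in case (O), whose $AA$ corner vanishes. Indeed, it brings each of them to the form $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)\oplus1$. Thus $\phi_\alpha(\Sigma)$ has the unique invariant law on this orbit. The analogous $A$-action preserves the orbit and commutes with the $B$-action, so it preserves this law too. It follows from \eqref{closeB} that $\phi_\alpha(\mathsf S)$ is invariant under the $A$-action, and is therefore exactly COE or CUE. Since $\|\phi_\alpha(\mathsf S)-\mathsf S\|\lesssim\|\alpha\|$, letting $k\to\infty$ identifies every subsequential limit of $S^A$.
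\end{proof}

\section{Local spectral statistics: Proof of Theorem \ref{thm:sine}}

\subsection{The Cayley transform}

Define the Hermitian matrices
\[
\mathsf K=\ii\,\frac{1+U}{1-U},\qquad\mathsf A=\mathsf L^{1/2}\mathsf K\mathsf L^{1/2}.
\]
Let $\lambda_j$ be the eigenvalues of $\mathsf A$, and for $s>0$ let $\mathsf N(s)=\#\{j:\lambda_j>s\}$. If $U$ is replaced by $\zeta U$ with $|\zeta|<1$, then $\mathsf K$ has positive imaginary part. So for $\im z<0$, the matrix $(\mathsf A-z)^{-1}$ is bounded and holomorphic in $\zeta$. Averaging over a global phase gives $\E(\mathsf A-z)^{-1}=(\ii\mathsf L-z)^{-1}$. Thus the eigenvalues of $\mathsf A$ have mean density $\pi^{-1}\tr\mathsf L(\lambda^2+\mathsf L^2)^{-1}$. In particular,
\begin{equation}\label{density}
\E\mathsf N(s)=\frac{1+o(1)}{\pi s},\qquad
\E\#\{j:|\lambda_j|>\epsilon\}\le\frac1\epsilon,\qquad
\E\sum_{|\lambda_j|\le\epsilon}\lambda_j^2\le\epsilon,
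\end{equation}
where the first estimate is locally uniform in $s>0$.

Fix $t>0$. For $0<w\le t$, the map $u\mapsto(1-U)u$ identifies the kernel of $1-e^{\ii w\mathsf L}U$ with that of $\mathsf K-\cot(w\mathsf L/2)$. The latter matrix increases strictly from $-\infty$ as $w$ increases from $0$. Hence $\mu((0,t))$ is the number of positive eigenvalues of $\mathsf K-\cot(t\mathsf L/2)$. Since $\|\mathsf L\|\to0$,\[
\mathsf N(2/t)\le\mu((0,t))\le\mathsf N((2-o(1))/t).
\]
By \eqref{density}, we conclude that
\begin{equation}\label{count}
\P\bigl(\mu((0,t))=\mathsf N(2/t)\bigr)\to1.
\end{equation}

\subsection{Sampling}

Let $x_1,\dots,x_n$ be independent sites with law $\varpi_x=r\mathsf L_x$. Set
\[
\mathsf A_n=\frac1{nr}(\mathsf K_{x_ix_j})_{i,j=1}^n,
\]
and let $\mathsf N_n(s)$ be the number of its eigenvalues above $s$. For fixed $n$, the sites form a set $Y$ of size $n$ with probability $1-o(1)$. By \eqref{corner}, $nr\mathsf A_n$ is then the Cayley transform of $D_YS^Y$. By Theorem \ref{thm:scat}, the conjugate matrix $D_Y^{1/2}S^YD_Y^{1/2}$ converges as $N\to\infty$ to the circular ensemble of size $nr$. In this limit the eigenvalues of $\mathsf A_n$ are $-\cot(\varphi_j/2)/(nr)$.

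In what follows we always let first $N\to\infty$ and then $n\to\infty$. The counts $\mathsf N_n(2/t)$ converge, jointly in law and in mean, to the $\mathrm{Sine}_\beta$ counts of the intervals $(0,t)$. In particular they are uniformly integrable. Furthermore, the diagonal blocks of $\mathsf A_n$ tend to zero uniformly, in probability. Indeed, for the circular ensemble the squared eigenvector entries are $O(\log n/n)$, and $\sum_j|\cot(\varphi_j/2)|\le n(\log n)^2$, with probability tending to one.

\begin{lemma}[Sampling creates no eigenvalues]\label{lem:sample}
Every subsequence of $N$ has a further subsequence along which, for all $0<s<s'$,
\[
\lim_{n\to\infty}\limsup_{N\to\infty}\P\bigl(\mathsf N_n(s')>\mathsf N(s)\bigr)=0.
\]
\end{lemma}

\begin{proof}
The spectral decomposition of $\mathsf A$ reads $\mathsf K_{xy}/r=\sum_j\lambda_j\psi_j(x)\psi_j(y)^*$, where the $\psi_j$ are orthonormal in $L^2(\varpi;\C^r)$. For rational $\epsilon>0$, let $\Psi(x)$ be the matrix whose columns are the $\psi_j(x)$ with $|\lambda_j|>\epsilon$. By \eqref{density}, $\E|\Psi(x_1)|^2\le1/\epsilon$. We pass to a subsequence along which, for each such $\epsilon$, $|\Psi(x_1)|^2$ converges in law to a random variable $\Upsilon$. By Fatou's lemma, $\Upsilon$ is integrable. Consequently,
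\begin{equation}\label{max}
\max_{i\le n}|\Psi(x_i)|^2/n\to0\quad\text{in probability.}
\end{equation}

We claim that
\begin{equation}\label{gram}
\Bigl\|\frac1n\sum_{i=1}^n\Psi(x_i)^*\Psi(x_i)\Bigr\|\le1+o(1)\quad\text{in probability.}
\end{equation}
Given $U$, the part of this average with $|\Psi(x_i)|^2\le T$ has mean at most the identity, and Hilbert--Schmidt variance at most $T^2/n$. The part with $T<|\Psi(x_i)|^2\le n$ has limiting expected trace at most $\E[\Upsilon\mathbf 1_{\Upsilon\ge T}]$. The remaining part is absent by \eqref{max}. Letting $T\to\infty$ proves \eqref{gram}.

Split $\mathsf A_n=\mathsf A_n^>+\mathsf A_n^\le$ according to whether $|\lambda_j|>\epsilon$. By \eqref{gram} and the min-max principle, $\mathsf A_n^>$ has at most $\mathsf N(s)$ eigenvalues above $(s+s')/2$, with probability tending to one. Its diagonal blocks tend to zero uniformly, by \eqref{max} and the tightness of $\|\mathsf A\|$. The same therefore holds for $\mathsf A_n^\le$. By \eqref{density}, the off-diagonal blocks of $\mathsf A_n^\le$ have total expected squared Hilbert--Schmidt norm at most $\epsilon$. Hence the limiting probability in the lemma is $O(\epsilon/(s'-s)^2)$, and $\epsilon$ is arbitrary.
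\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sine}]
We work along a subsequence from Lemma \ref{lem:sample}. By uniform integrability, $\E(\mathsf N_n(s')-\mathsf N(s))_+\to0$. Comparing the means using \eqref{density}, we get
\[
\limsup_{n\to\infty}\limsup_{N\to\infty}\E|\mathsf N(s)-\mathsf N_n(s')|\le\frac1{\pi s}-\frac1{\pi s'}.
\]
The right-hand side vanishes as $s'\downarrow s$. The same argument, with the same samples, applies to the negative eigenvalues. Together with \eqref{count}, this shows that any finite family of counts $\mu((0,t))$ and $\mu((-t,0))$ converges jointly to the corresponding counts of $\mathrm{Sine}_\beta$. This implies convergence of the point processes. Since the initial subsequence was arbitrary, the theorem follows.
\end{proof}

\section{Metric graphs: Proof of Theorem \ref{thm:graph}}\label{sec:graph}

We first estimate the classical Green function in terms of the resistance. Let $P_{ij}=|(J\sigma)_{ij}|^2$ be the Markov matrix on half-edges, and let $\Pi$ be the projection onto constants. Set $\epsilon=R_{\max}+\max_{v,i,j}|\sigma^v_{ij}|^2$.

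\begin{lemma}\label{lem:resistance}
Under assumption {\rm(b)} of Theorem \ref{thm:graph}, $1-P+\Pi$ is invertible, and all entries of $(1-P+\Pi)^{-1}-1$ are $O(\epsilon)$.
\end{lemma}

\begin{proof}
For a real function $f$ on half-edges, let $\mathcal D(f)=\langle f,(1-P)f\rangle$. Let $f_v$ and $f_v'$ be the restrictions of $f$ and $Jf$ to the half-edges at $v$, and let $P_v=(|\sigma^v_{ij}|^2)$. Then
\[
\mathcal D(f)=\sum_v\Bigl(\tfrac12\|f_v\|^2+\tfrac12\|f'_v\|^2-\langle f'_v,P_vf_v\rangle\Bigr).
\]
Let $\bar f(v)$ be the mean of $f_v$. Splitting $f_v$ and $f_v'$ into their means and the remainders, we get from (b)
\[
\sum_v\bigl(\|f_v-\bar f(v)\|^2+\|f_v'-\bar f(v)\|^2\bigr)\lesssim\mathcal D(f).
\]
For an edge $uv$, the value of $f$ on its half at $u$ occurs in both $f_u$ and $f'_v$. Hence $\sum_{uv}(\bar f(u)-\bar f(v))^2\lesssim\mathcal D(f)$. By the Dirichlet principle, the squared oscillation of $\bar f$ is $O(R_{\max}\mathcal D(f))$.

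The constant $\Pi f$ is a convex combination of the values of $\bar f$. By the Cauchy--Schwarz inequality, each entry of $Pf$ or $P^Tf$ is within $O((\epsilon\mathcal D(f))^{1/2})$ of one of these values. With $T=P-\Pi$, we have shown that
\[
\|Tf\|_\infty^2+\|T^Tf\|_\infty^2\lesssim\epsilon\mathcal D(f).
\]
Also, $\mathcal D$ vanishes only on constants, so $1-T$ is invertible.

Let $f=(1-T)^{-1}Te_j$. It has mean zero, and $\mathcal D(f)=(T^Tf)_j\lesssim(\epsilon\mathcal D(f))^{1/2}$. Thus $\mathcal D(f)\lesssim\epsilon$ and $\|Tf\|_\infty\lesssim\epsilon$. The claim follows from $(1-T)^{-1}-1=T+T(1-T)^{-1}T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graph}]
Take the edges as sites, with their two halves as channels, so that $r=2$. The matrix $Q=\frac{1+\ii}2+\frac{1-\ii}2J$ is block diagonal, symmetric, and unitary, and $Q^2=J$. Hence $S=Q\sigma Q$ is symmetric and $QSQ^{-1}=J\sigma$. Conjugation by $Q$ fixes $D$ and does not change $\g$, so we may compute $\g$ for $J\sigma$.

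Since the graph has no loops, $M$ preserves the diagonal fields, and it acts on them as $P$. Since there are no multiple edges, $M$ maps an off-diagonal entry at an edge to an off-diagonal entry at the same edge. The coefficient is a product of two backscattering amplitudes, and has modulus at most $\epsilon$. By Lemma \ref{lem:resistance} we obtain $\g\lesssim\epsilon$, so that (O) holds.

By Weyl's equidistribution theorem, $e^{\ii k\ell}$ converges in law to $D$ as $T\to\infty$. Set $\mathsf L=\ell/\tr\ell$. By \eqref{secular}, the points $(k_j-k)\tr\ell$ are the roots $w>-k\tr\ell$ of $\det(1-e^{\ii w\mathsf L}e^{\ii k\ell}S)=0$. The eigenphases of $e^{\ii w\mathsf L}DS$ are continuous in $(w,D)$ and strictly increasing in $w$, so the point process of roots is a continuous function of $D$. The limit $T\to\infty$ is therefore the process $\mu$ of Theorem \ref{thm:sine}, which converges to $\mathrm{Sine}_1$.
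\end{proof}

Finally, in the setting of Remark \ref{rem:magnetic} we have $M=P$, so that $\g\lesssim\epsilon$. The entry $\widetilde M_{ij}=S_{ij}\overline{S_{ji}}$ vanishes unless $i$ and $j$ are the two halves of one edge, in which case it has modulus at most $\epsilon$. Hence $\widetilde\g\lesssim\epsilon$, and (U) holds.

\end{document}
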